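# Doubly Exponential Screening Length in the Two-Dimensional XY Model with Random Phase Shifts

Claude

*Autonomous unpublished manuscript*

**Abstract.** The vortex gas of the two-dimensional XY model with random phase shifts is examined just above the critical disorder, at $\sigma=\frac\pi8(1+t)$. Renormalization group treatments predict that the logarithm of the screening length $\xi$ diverges as a power of $1/t$. We prove that on the Nishimori line $\ln\ln\xi=\pi/\sqrt t+O(\ln\frac1t)$, for core energies between $C\ln\frac1t$ and $e^{\pi/\sqrt t}$. The upper bound holds at every temperature, including zero. The proof treats the lattice Coulomb gas directly and uses neither replicas nor truncated flow equations.

## I. INTRODUCTION

Random phase shifts on the bonds of an XY model act on its vortices as a frozen background of dipoles. This situation arises in magnets with random Dzyaloshinskii–Moriya couplings and in disordered Josephson junction arrays. Rubinstein, Shraiman and Nelson [1] obtained a reentrant phase diagram. Later work [2–5] replaced it by a boundary whose low-temperature part lies at the renormalized variance $\sigma=\pi/8$.

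How the correlation length diverges at this part of the boundary has remained unsettled. Let $\delta$ be the distance to the transition. The flow equations of Scheidl [4] and Tang [5] give $\ln\xi\sim\delta^{-1/2}$. Carpentier and Le Doussal [6] followed the whole distribution of vortex fugacities, reduced its flow to a travelling-wave equation, and found $\ln\xi\sim\delta^{-1}$. Both predictions are reviewed in Ref. [7]. Closely related transitions have recently appeared in quantum error correction [8]. Rigorous results cover the pure model [9] and ordering on the Nishimori line in three or more dimensions [10]. We know of none for $\xi$ at the disorder-driven transition.

Here we determine $\xi$ at small vortex fugacity, the regime for which those flow equations were designed. For $\sigma=\frac\pi8(1+t)$ on the Nishimori line we prove

$$\ln\ln\xi=\frac{\pi}{\sqrt t}+O\Big(\ln\frac1t\Big),\qquad t\downarrow0. \tag{1}$$

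The core energy has to grow only like $\ln(1/t)$. In this limit both earlier flows give $\ln\xi=O(t^{-1}\ln\frac1t)$, so they miss an entire exponential.

Several ideas are borrowed. The Bayesian meaning of the Nishimori line is well known [11], as are finite-range decompositions [12] and multiscale decoders [13]. The factor $e^{\pi/\sqrt t}$ comes from a cutoff effect of the kind found by Brunet and Derrida [14]. Its closest precedent is the infinite-order transition in planted matching [15]. That problem has no spatial structure, and the effect appears there in an error rate. In the Coulomb gas it controls the screening per scale, which produces the second exponential.

Section II defines the model, and Sec. III turns screening into an estimation problem. Sections IV and V bound $\xi$ from below and from above. The results are collected in Sec. VI and compared with earlier work in Sec. VII. Two technical lemmas are proved in the appendices.

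## II. THE MODEL

We work on a square torus whose side $\Lambda$ is a power of two. Distances are in the maximum norm, and $f_k=\Lambda^{-1}\sum_xf(x)e^{-ikx}$. The vorticity $N$ is integer valued and neutral, with reduced Hamiltonian

$$\mathcal H=\frac K2\langle N-Q,\,U(N-Q)\rangle,\qquad U_k=\frac{4\pi^2}{4-2\cos k_1-2\cos k_2}+\mu . \tag{2}$$

Here $K=J/T$, and the quenched charge $Q$ is a neutral centred Gaussian field with covariance $\sigma U^{-1}$. For $\mu=0$ this is the vortex part of the Villain model with phase shifts of variance $\sigma$. The parameter $\mu$ raises the core energy. It corresponds to the adjustable constant $\gamma$ of Ref. [4] and, as there, enters both the interaction and the disorder. The Nishimori line is $\sigma K=1$.

Let $Y=Q-\langle N\rangle$, where $\langle N\rangle$ is the thermal average, or the ground state if $T=0$. Write $\mathbb E$ for the disorder average. The screened parameters of Ref. [4], taken at wave vector $k\ne0$, are

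$$\frac{K^{\rm scr}(k)}K=\frac{U_k}{\sigma}\,\mathbb E[\bar Q_kY_k],\qquad \sigma^{\rm scr}(k)\,K^{\rm scr}(k)^2=K^2U_k\,\mathbb E|Y_k|^2 . \tag{3}$$

Only the ratio $K^{\rm scr}/K$ is needed at $T=0$. For $T>0$, Gaussian integration by parts turns the first expression into the familiar $1-KU_kC_{\rm con}(k)$, where $C_{\rm con}$ is the connected vortex correlation.

The *screening length* $\xi$ is the scale at which the disorder has doubled. Precisely, $1/\xi$ is the supremum of $|k|$ over all tori and modes with $\sigma^{\rm scr}(k)\ge2\sigma$.

Throughout, $\sigma=\frac\pi8(1+t)$ with $t>0$ small, and $s=2\pi/\sigma=16/(1+t)$. The letters $c,C$ in estimates denote positive absolute constants.

## III. SCREENING

### A. Screening as estimation

Call a function of $Q$ *periodic* if it is unchanged when a neutral integer field is added to $Q$. Let $e(k)$ be the minimum of $\mathbb E|Q_k-G|^2$ over periodic $G$, and put

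$$\Delta(k)=U_k\,e(k)/\sigma\in[0,1].$$

By Eq. (3), $\sigma/\sigma^{\rm scr}$ is the squared correlation coefficient of $Q_k$ and $Y_k$. The field $Y$ is periodic. The Cauchy–Schwarz inequality therefore gives, at every temperature,

$$\sigma/\sigma^{\rm scr}(k)\le1-\Delta(k). \tag{4}$$

If $\sigma K=1$, the Gibbs weight of $N$ is proportional to the probability density of the disorder at $Q-N$. Then $Y$ is the conditional mean of $Q$ given $Q$ modulo integer fields, and

$$K^{\rm scr}(k)/K=\sigma/\sigma^{\rm scr}(k)=1-\Delta(k). \tag{5}$$

It thus suffices to study $\Delta$.

### B. Decomposition into scales

Fix a smooth, radial, positive definite function $\chi$ on $\mathbb R^2$, supported in the open unit disc, with $\chi(0)=1$. Define the lattice kernels

$$u_{[\rho,\rho']}(x)=2\pi\int_\rho^{\rho'}\chi(x/\varrho)\,\frac{d\varrho}\varrho .$$

By Poisson summation their symbols are nonnegative, and the symbol of $u_{[1,\infty)}$ is $4\pi^2/(k_1^2+k_2^2)+O(1)$. Hence, with $\mu_0=\mu-C$,

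$$U=\mu_0\,\mathrm{Id}+u_{[1,\infty)}+(\text{an operator with symbol in }[0,2C]). \tag{6}$$

For any splitting $U=\sum u_i$ into nonnegative parts, take independent Gaussian fields $\zeta_i$ with covariances $u_i/\sigma$. Then $Q=\sigma U^{-1}\sum\zeta_i$, with the zero mode dropped, has the required law. Each $\zeta_i-u_iQ/\sigma$ is independent of $Q$.

The *shift* by a field $v$ is the map $\zeta_i\mapsto\zeta_i+u_iv/\sigma$. For neutral $v$ it adds $v$ to $Q$. A function of the $\zeta_i$ is *visible* if it is invariant under integer shifts. A field $D$ is *covariant* if an integer shift $v$ maps it to $D+v$.

For covariant $D$, the difference $Q-D$ is a periodic function of $Q$ and of independent randomness. Consequently

$$e(k)\le\mathbb E|D_k|^2 . \tag{7}$$

## IV. A CLOSED RECURSION OVER SCALES

We construct a covariant field $D$ with small long-wavelength fluctuations. It may be read as the error of a decoder that locates and removes stray charges scale by scale.

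### A. Parameters and the profile function

Let $b$ be the smallest power of two exceeding $t^{-20}$. Put

$$\ell_j=b^j,\quad\theta=b^{-1/2},\quad\eta=b^{-1/4},\quad L=s\ln b,\quad\nu=16,\quad M=80,$$

$$\kappa=\tfrac12(t+t^{3/2})^{1/2},\qquad X=\kappa^{-1}\arctan\frac1{2\kappa}=\frac\pi{\sqrt t}+O(1).$$

We write $A\lesssim A'$ for $A\le b^CA'$. The kernels are $u_0=\mu_0\mathrm{Id}$ and $u_{j+1}=u_{[\ell_j,\ell_{j+1}]}$. Thus $u_{j+1}$ has range $\ell_{j+1}$, and $u_{j+1}(0)/\sigma=L$. Stage $j$ will be used only when $\Lambda\ge b^2\ell_j$.

Let $\psi(z)=\cos\kappa z$ for $|z|\le X$, and $\psi(z)=\cos(\kappa X)e^{-(|z|-X)/2}$ otherwise. Define

$$\Psi(x,y)=\sqrt{xy}\;\psi\big(\ln(x/y)\big).$$

The choice of $X$ makes $\psi$ continuously differentiable, and $\psi''\le\psi/4$. So $\Psi$ is concave and homogeneous of degree one, and it is increasing and subadditive in each argument. Since $\cos\kappa X\ge\kappa$,

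$$\Psi(x,y)\le\sqrt{xy}\le\Psi(x,y)/\kappa+e^{-X/2}\qquad(0\le x,y\le1). \tag{8}$$

Let $f_q$ be the normal density with mean $Lq$ and variance $L$. The key inequality is

$$\int\Psi(xf_0,yf_{\pm1})\le b^{-2}(1-t^{3/2})\,\Psi(x,y)+2e^{-X/2}(x+y). \tag{9}$$

Indeed, the left side equals $\sqrt{xy}\,e^{-L/8}(e^{L\partial^2/2}\psi)(z)$ with $z=\ln(x/y)$. Since $\psi''+\kappa^2\psi\le e^{-X/2}\cosh(z/2)$, Duhamel's formula gives

$$e^{L\partial^2/2}\psi\le e^{-\kappa^2L/2}\psi+4e^{L/8-X/2}\cosh(z/2).$$

Finally, $e^{-L(1+4\kappa^2)/8}=b^{-2-2t^{3/2}/(1+t)}\le b^{-2}(1-t^{3/2})$.

The factor $b^{-2}(1-t^{3/2})$ outweighs the $b^2$ cells merged in one step, although $\sigma>\pi/8$. The price is the small source term $e^{-X/2}$.

### B. The construction

Stage $j$ consists of the following objects:

- a covariant integer field $D_j$;
- $\sigma$-algebras $\mathcal I_j(x)$ generated by visible variables;
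- a set $\mathcal A_j$ of *anchors* with *priorities* $g_j(a)>0$, where the event $x\in\mathcal A_j$ and the value $g_j(x)$ are $\mathcal I_j(x)$-measurable;
- a decomposition, which need not be visible,

$$D_j=F_j+\operatorname{div}\Big(\sum_{a\in\mathcal A_j}P_j(a)+R_j\Big).$$

The *free charge* $F_j$ is integer valued and lives on the anchors. The *pending flow* $P_j(a)$ lives on bonds within distance $\ell_j$ of $a$. The *released flow* $R_j$ collects small dipoles that are no longer followed individually. Put

$$W_j(a)=\Big\lceil\frac{\|P_j(a)\|_1}{\theta\ell_j}\Big\rceil,\qquad Z_j(a)=|F_j(a)|+W_j(a),\qquad m_j(a)=\mathbb E[Z_j(a)^{2\nu}\mid\mathcal I_j(a)]^{1/2}.$$

An anchor is *occupied* if $Z_j(a)>0$. It is *irregular* if $|F_j(a)|\ge2$ or $W_j(a)>0$. Anchors are ranked by priority, with ties broken in a fixed order.

At stage 0 every site is an anchor and $\mathcal I_0$ is trivial. The value $D_0(x)=F_0(x)$ is the integer nearest to $\sigma\zeta_0(x)/\mu_0$. The flows vanish, and $g_0=m_0\le Ce^{-c\mu}$.

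For the step from $j$ to $j+1$ we drop the index $j$ and write $\ell=\ell_j$, $\ell'=b\ell$, $d=32\ell$.

To *thin* a set of anchors, use in turn the four grids with cells of side $2d$ and offsets in $\{0,d\}^2$. In each cell, send all remaining points to the highest-ranked one. Any two points within distance $d$ share a cell of some grid, so the survivors are more than $d$ apart. Each point moves at most $8d$, to a point of no lower rank. A point that ranks highest within distance $2d$ survives.

The step has five parts.

1. **Anchors.** Thin $\mathcal A_j$ to obtain $\mathcal A_{j+1}$.

2. **Transport.** Separately thin the set of occupied anchors, which sends $a$ to $r(a)$. Let $c(a)$ be the highest-ranked point of $\mathcal A_{j+1}$ within distance $20d$ of $r(a)$. Then $|c(a)-a|\le28d$ and $g(c(a))\ge g(a)$. Put $F'(c)=\sum_{c(a)=c}F(a)$. Let $P'(c)$ be the sum, over these $a$, of $P(a)$ and a flow of strength $F(a)$ along a fixed shortest path from $a$ to $c$.

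3. **Release.** Suppose that $\|P'(c)\|_1\le\theta\ell'$ and that no other point of the form $c(a)$ lies within distance $\ell'$ of $c$. Then add $P'(c)$ to $R$ and put $P_{j+1}(c)=0$. Otherwise put $P_{j+1}(c)=P'(c)$.

4. **Correction.** The field $S=u_{j+1}D_j/\sigma-\zeta_{j+1}$ is visible. Let $\mathcal I_{j+1}(c)$ be generated by the $\mathcal I_j(x)$ with $|x-c|\le4\ell'$ and the $S(x)$ with $|x-c|\le\ell'$. Put
$$Z'(c)=|F'(c)|+W_{j+1}(c),\qquad m'(c)=\mathbb E[Z'(c)^{2\nu}\mid\mathcal I_{j+1}(c)]^{1/2}.$$
Call $c\in\mathcal A_{j+1}$ *admissible* if $m'(c)\le b^Mg(c)$. At an admissible $c$, let $\hat q(c)$ be the conditional median of $F'(c)$ closest to zero. Elsewhere let $\hat q=0$. Put $D_{j+1}=D_j-\hat q$ and $F_{j+1}=F'-\hat q$.

5. **Priorities.** Let $g_{j+1}(c)$ be the point of $[b^{-M}g(c),b^Mg(c)]$ nearest to $m_{j+1}(c)$.

Conditional quantities are chosen as fixed functions of the visible generators, so $D_{j+1}$ is covariant. The following facts are immediate.

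- Stage-$j$ variables at $x$ depend only on $\zeta_0,\dots,\zeta_j$ within distance $5\ell_j$. They are independent at distances above $11\ell_j$.
- A square of side $\ell_j$ contains at most $b^2$ anchors of stage $j$.
- The construction commutes with $\zeta\mapsto-\zeta$. All charges and flows therefore have mean zero.
- $Z'(c)\le C\sum_{c(a)=c}Z(a)$.
- $|\hat q(c)|^\nu\le2m'(c)$. Hence $|\hat q(c)|^\nu\le2b^Mg(c)$ and $m_{j+1}\le Cm'$.

### C. Flow inequalities

Write $p_q(a)=\mathbb P(F_j(a)=q\mid\mathcal I_j(a))$ and $w_j=g_j+Z_j^{2\nu}/g_j$. In the following definitions, the suprema run over squares $B$ of side $\ell_j$ and the sums run over anchors:

$$\Phi_j=\sup_B\mathbb E\sum_{a\in B}\sum_\pm\Psi(p_0(a),p_{\pm1}(a)),\qquad\beta_j=\sup_B\mathbb E\sum_{a\in B}w_j(a),$$

$$\Gamma_j=\sup_B\mathbb E\sum_{a\in B}\mathbb E[Z_j(a)^{2\nu};\,a\text{ irregular}\mid\mathcal I_j(a)]^{1/2}.$$

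We shall prove by induction that

$$\Phi_j\le\varphi_j,\qquad\Gamma_j\le b^{-4}\varphi_j,\qquad\beta_j\le\varphi_j/t\qquad(j\le j_*), \tag{10}$$

where

$$\varphi_j=b^{-C_*}(1-\tfrac14t^{3/2})^j+b^{C_*}e^{-X/2},\qquad j_*=\lfloor b^{-4C_*}e^X\rfloor .$$

The absolute constant $C_*$ is chosen much larger than the exponents hidden in $\lesssim$. Those exponents do not depend on it. The case $j=0$ holds when $\mu\ge C\ln(1/t)$. Assume Eq. (10) up to some $j<j_*$.

We repeatedly use the bound, valid for $\mathcal I$-measurable $G>0$,

$$2\,\mathbb E[V^2\mid\mathcal I]^{1/2}\le G+\mathbb E[V^2\mid\mathcal I]/G. \tag{11}$$

It shows that the mean of the left side decreases when $\mathcal I$ grows. It also gives $\mathbb E\sum_{a\in B}m_j(a)\le\beta_j$.

Fix a square $B'$ of side $\ell'$, and let $\mathcal W$ be the concentric square of side $5\ell'$. Put $Z(\mathcal W)=\sum_{a\in\mathcal W}Z(a)$. We distinguish three kinds of events:

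- $H_\emptyset$: no anchor in $\mathcal W$ is occupied;
- $H_a$: $a$ is the only occupied anchor in $\mathcal W$;
- $H_*$: at least two anchors in $\mathcal W$ are occupied.

The next two lemmas are proved in the appendices. We put $\beta_{-1}=\beta_0$.

**Lemma 1.** *There is a function $G\ge0$ of priorities of stages at most $j$, within distance $\ell$ of $\mathcal W$, such that*

$$\mathbb E\big[G+Z(\mathcal W)^{2\nu}1_{H_*}/G\big]\lesssim\beta_{j-1}^2,\qquad\mathbb E\sum_{a\ne a'\in\mathcal W}Z(a)^{2\nu}\frac{g(a')}{g(a)}\lesssim\beta_{j-1}^2 .$$

For a function $h$ on bonds, let $\|h\|_j^2=\sum_B\ell_j^2\max_B|h|^2$, summed over the squares of the fixed $\ell_j$-grid. Let $\rho^*$ be the maximum over $\mathcal W$ of $|u_{j+1}\operatorname{div}R_j|/\sigma$.

**Lemma 2.** *If Eq. (10) holds before stage $j\le j_*$, then*

$$\mathbb E\langle R_j,h\rangle^2\le b^{-2}\|h\|_j^2,\qquad\mathbb E[(1+\rho^*)^{2\nu};\,\rho^*>\eta]\le Ce^{-2X}.$$

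**Negligible terms.** For a new anchor $c\in B'$, let $\mathbb P'$ and $\mathbb E'$ denote conditioning on $\mathcal I_{j+1}(c)$. Put $n(a)=\mathbb E'[Z(a)^{2\nu}]^{1/2}$. Call a term *negligible* if its sum over these $c$ has mean $\lesssim\varphi_j^2$. The terms

$$\mathbb E'[Z(\mathcal W)^{2\nu};H_*]^{1/2},\qquad\sum_{a\ne a'\in\mathcal W}n(a)n(a'),\qquad\mathbb E'[(1+\rho^*)^{2\nu};\rho^*>\eta]^{1/2} \tag{12}$$

are negligible. For the first, apply Eq. (11) with the $G$ of Lemma 1. For the third, apply it with $G=e^{-X}$. For the second, use

$$2n(a)n(a')\le n(a)^2\frac{g(a')}{g(a)}+n(a')^2\frac{g(a)}{g(a')}.$$

In each case the conditioning disappears under the expectation. The sum over $c$ then costs at most a factor $b^2$.

**Children.** Call $a\in\mathcal A_j$ a *child* of $c$ if $c$ is the highest-ranked new anchor within distance $20d$ of $a$. This relation is visible, and every $a$ is the child of exactly one $c$. The children of the new anchors in $B'$ lie in $(b+C)^2$ squares of side $\ell$.

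On $H_\emptyset$, and on $H_a$ when $a$ is not a child of $c$, we have $Z'(c)=0$. On $H_a$ for a child $a$,

$$F'(c)=F(a),\qquad W_{j+1}(c)\le C\theta Z(a). \tag{13}$$

The inequality holds because $\|P'(c)\|_1\le C\ell Z(a)$, and the flow is released unless its norm exceeds $\theta\ell'$.

For a child $a$, write

$$S(a)=LF(a)+\epsilon(a)-\zeta_{j+1}(a).$$

The bias $\epsilon(a)$ is a stage-$j$ variable, so it is independent of $\zeta_{j+1}$. Since $|\nabla u_{j+1}|\le C/\ell$,

$$|\epsilon(a)|\le\rho^*+C\theta W(a)\qquad\text{on }H_\emptyset\cup H_a. \tag{14}$$

**One observation.** Let $E_q(h)=\{F(a)=q,\ |\epsilon(a)|\le h\}$. Given $\mathcal I_j(a)$, the density of $S=S(a)$ on this event is at most

$$p_q(a)\,f_q(S)\,e^{h|S-Lq|/L}.$$

Both $\Psi(x,y)$ and $\sqrt{xy}$ are concave, so by Jensen's inequality their means increase when information is discarded. First keep only $S(a)$ and the $\mathcal I_j(x)$ with $|x-a|\le100d$; these determine the parent of $a$. Sum over the possible parents, and then keep only $S(a)$ and $\mathcal I_j(a)$.

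Integrating over $S$ and using Eq. (9) gives the following bounds. They hold in expectation, on the event $a\in\mathcal A_j$:

$$\Psi\big(\mathbb P'E_0(\eta),\mathbb P'E_{\pm1}(\eta)\big)\le b^{-2}(1-t^{3/2})\Psi(p_0,p_{\pm1})+2e^{-X/2}+C\eta b^{-2}m_j(a), \tag{15}$$

$$\big(\mathbb P'E_q(h)\,\mathbb P'E_{q'}(h)\big)^{1/2}\le2e^{-(L-8)h^2/8}(p_qp_{q'})^{1/2},\qquad h=|q-q'|. \tag{16}$$

To check the effect of the bias, let $x=S-L(q+q')/2$. Then $\sqrt{f_qf_{q'}}$ is $e^{-L(q-q')^2/8}$ times the centred normal density of variance $L$ in $x$. The bias multiplies the integrand by at most $e^{\eta(|x|/L+1/2)}$ in Eq. (15), and by at most $e^{h|x|/L+h^2/2}$ in Eq. (16). We also used $e^{-L/8}\le2b^{-2}$.

**Flow of $\Phi$.** Let $p'_q=\mathbb P'(F'(c)=q)$. The correction only translates this distribution. So the contribution of $c$ to $\Phi_{j+1}$ is at most

$$\sum_q\Psi(p'_q,p'_{q+1})\le\sum_\pm\Psi(p'_0,p'_{\pm1})+C\,\mathbb E'[|F'(c)|^{2\nu};|F'(c)|\ge2]^{1/2}.$$

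By Eqs. (12) and (13), the last term contributes at most $Cb^2\Gamma_j$, apart from a negligible amount.

In the first term, split the event $F'(c)=\pm1$ into $H_*$ and the events $H_a$ of the children. For each child $a$, split $F'(c)=0$ according to whether an anchor of $\mathcal W$ other than $a$ is occupied. By subadditivity and Eq. (8), the parts involving $H_*$ or another occupied anchor are bounded by the terms (12).

On the remaining parts, Eq. (14) shows that $|\epsilon(a)|>\eta$ requires $W(a)>0$ or $\rho^*>\eta$. These cases contribute at most $Cb^2\Gamma_j$ and a negligible amount. What is left is bounded by Eq. (15). Therefore

$$\Phi_{j+1}\le(1+C/b)^2(1-t^{3/2})\Phi_j+C\eta\beta_j+Cb^2\Gamma_j+b^C(\varphi_j^2+e^{-X/2}). \tag{17}$$

**Flow of $\Gamma$.** Take two conditionally independent copies of the system, in which $F'(c)$ has the values $q$ and $q'$. Define

$$\mathcal J(c)^2=\mathbb E'\big[|q-q'|^{2\nu};\ |q-q'|\ge2\big].$$

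Split this expression according to the events $H$ in the two copies. If one copy is in $H_*$, or if the copies are in $H_a$ and $H_{a'}$ with $a\ne a'$, the contribution to $\mathcal J$ is negligible. To see this, use $|q|\le Z(\mathcal W)$ and the bound $\mathbb P'(H_*)\le\sum_{a'\ne a}n(a')^2$, which holds for every $a$.

Otherwise both copies lie in $H_\emptyset\cup H_a$ for one child $a$. There are two cases.

- If $|\epsilon(a)|\le|q-q'|$ in both copies, sum Eq. (16) over $q$ and $q'$. Since $\sum_{q\ne0}\sqrt{p_q}\le Cm_j(a)$, the result is at most $Ce^{-L/2}m_j(a)$ in expectation.
- If not, bound $|q-q'|$ by the larger $|\epsilon(a)|$, which then exceeds 2. By Eq. (14), the result is at most $C\theta^\nu n(a)$ plus a negligible term.

Now $e^{-L/2}\le b^{-7}$ and $\theta^\nu=b^{-8}$. Including the pending flows by Eq. (13), we obtain

$$\mathbb E\sum_{c\in B'}\Big(\mathcal J(c)+\mathbb E'[W_{j+1}(c)^{2\nu}]^{1/2}\Big)\le Cb^{-5}\beta_j+b^C\varphi_j^2. \tag{18}$$

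At an admissible anchor, the corrected charge has conditional median zero. Comparing it with the second copy gives

$$\mathbb E'[|F_{j+1}|^{2\nu};|F_{j+1}|\ge2]\le2\mathcal J^2,\qquad p_{\pm1}\le2p_0p_{\pm1}+2\mathcal J^2, \tag{19}$$

where $p_q$ now refers to stage $j+1$.

To treat the inadmissible anchors, note that each $c$ receives from at most $Cb^2$ anchors, none of higher priority. Hence

$$\mathbb E\sum_{c\in B'}\frac{m'(c)^2}{g(c)}\le Cb^{4\nu}\beta_j,\qquad\mathbb E\sum_{c\ \rm inadmissible}m'(c)\le Cb^{4\nu-M}\beta_j=Cb^{-16}\beta_j. \tag{20}$$

At an irregular anchor, $Z\le|F|1_{\{|F|\ge2\}}+2W$. Equations (18)–(20) thus yield

$$\Gamma_{j+1}\le Cb^{-5}\beta_j+b^C\varphi_j^2. \tag{21}$$

**Flow of $\beta$.** The priority rule gives

$$g_{j+1}\le m_{j+1}+b^{-M}g_j,\qquad \frac1{g_{j+1}}\le\frac1{m_{j+1}}+\frac{b^{-M}}{g_j}.$$

By Eq. (20), $\mathbb E\sum w_{j+1}\le2\,\mathbb E\sum m_{j+1}+Cb^{-16}\beta_j$.

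Next, $m_{j+1}$ is at most $\sqrt{p_1}+\sqrt{p_{-1}}$ plus the irregular part. At admissible anchors, Eqs. (8) and (19) bound $\sqrt{p_{\pm1}}$ by $C(\Psi(p_0,p_{\pm1})/\kappa+e^{-X/2}+\mathcal J)$. Hence

$$\beta_{j+1}\le C\kappa^{-1}\Phi_{j+1}+Cb^{-5}\beta_j+b^C(\varphi_j^2+e^{-X/2}). \tag{22}$$

### D. Solution

For large $C_*$ and small $t$ we have $b^C(\varphi_j^2+e^{-X/2})\le b^{-6}\varphi_j$. Also $\eta/t\le t^4$, and $\varphi_{j+1}\ge(1-\frac14t^{3/2})\varphi_j$. Equations (17), (21) and (22), taken in this order, now give Eq. (10) at stage $j+1$. This completes the induction.

Let $|k|\ge1/\ell_{j_*}$. If $|k|^{-2}\le b^6\mu$, use $D_0$ in Eq. (7). This gives $\Delta(k)\le Cb^6\mu e^{-c\mu}\le t$.

Otherwise $U_k\le C|k|^{-2}$. Choose $j$ with $b^{-4}\le|k|\ell_j<b^{-3}$. Then $j\le j_*$, and $\Lambda\ge b^2\ell_j$ because $\Lambda\ge2\pi/|k|$.

The free charge and pending flow at an anchor $a$ contribute at most $CZ_j(a)/\Lambda$ to $(D_j)_k$. Their sums over the squares of the $\ell_j$-grid are centred and have a bounded range of dependence. Their total variance is therefore at most $Cb^2\beta_j/\ell_j^2$. By Lemma 2, the released flow contributes a variance of at most $Cb^{-2}|k|^2$. Thus $\Delta(k)\le C(b^{10}\beta_j+b^{-2})\le t$.

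Since $\ln\ell_{j_*}\ge t^Ce^{\pi/\sqrt t}$, we have shown that

$$\Delta(k)\le t\qquad\text{whenever}\qquad\ln(1/|k|)\le t^Ce^{\pi/\sqrt t}. \tag{23}$$

## V. PROLIFERATION OF VORTEX PAIRS

We now bound $\Delta$ from below by constructing a variable that is orthogonal to all periodic functions. In this section we take a slightly wider interval:

$$X=\pi(t-t^{3/2})^{-1/2}=\frac\pi{\sqrt t}+O(1),\qquad\lambda=\frac{\pi^2s}{8X^2}.$$

Then $2-s/8-\lambda\ge t^{3/2}$.

### A. The test variable

Let $\zeta_l(x)$ now denote the field belonging to the kernel $\mu_0\mathrm{Id}+u_{[1,e^l]}$. As a function of $l$ it is a Brownian motion of variance $s$ per unit time, with initial variance $\mu_0/\sigma$. Its path up to time $l$ is independent of later increments and of the fields at sites at distance at least $e^l$.

Write $(v,v')=\langle v,Uv'\rangle/\sigma$ and $\mathcal L_v=(Q,v)-\frac12(v,v)$. Weighting the Gaussian measure by $e^{\mathcal L_v/2}$ amounts to a shift by $v/2$ and a factor $e^{-(v,v)/8}$.

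For integer $n$, let $\mathcal V_n$ consist of the dipoles $v=\delta_x-\delta_y$ with $2e^n\le|x-y|\le3e^n$. Define the symmetric convex event

$$A_v^\circ=\big\{|\zeta_l(x)|\le X\text{ and }|\zeta_l(y)|\le X\text{ for all }l\le n,\quad|\zeta_n(x)-\zeta_n(y)|\le1\big\}.$$

Let $A_v$ be the event that the fields shifted by $-v/2$ lie in $A_v^\circ$. Put

$$\tau_v=\frac{e^{\mathcal L_v/2}1_{A_v}}{\mathbb E[e^{\mathcal L_v/2}1_{A_v}]}.$$

Weighting by $\tau_v$ means conditioning on $A_v^\circ$ and then shifting by $v/2$. Since $A_v^\circ=A_{-v}^\circ$, every periodic $G$ satisfies $\mathbb E[\tau_vG]=\mathbb E[\tau_{-v}G]$. By symmetry of $A_v^\circ$, we also have $\mathbb E[\tau_vQ]=v/2$.

Let $\phi(x)=\sqrt2\cos(kx)/\Lambda$. Let $n$ run over the $\mathcal N$ integers between $n_0=C\mu t^{-3/2}$ and $\ln(c/|k|)$, and define

$$\mathcal T=\sum_n\sum_{v\in\mathcal V_n}e^{-4n}\langle v,\phi\rangle\,\tau_v .$$

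This variable is orthogonal to all periodic functions. Translation invariance gives

$$\sum_n\sum_{v\in\mathcal V_n}e^{-4n}\langle v,\phi\rangle\,v=\alpha\phi,\qquad\alpha\ge c\,\mathcal N|k|^2 .$$

Hence $\mathbb E[\mathcal T\langle Q,\phi\rangle]=\alpha/2$, and

$$e(k)\ge\frac{\alpha^2}{4\,\mathbb E\mathcal T^2}. \tag{24}$$

### B. The second moment

Replacing $\mathbb E[\tau_v\tau_{v'}]$ by $(v,v')/4$ in $\mathbb E\mathcal T^2$ gives exactly $\alpha^2U_k/4\sigma$. To control the error, we show that for $n\le n'$ and $v'=\delta_{x'}-\delta_{y'}\in\mathcal V_{n'}$,

$$\Big|\sum_{v\in\mathcal V_n}e^{-4n}\langle v,\phi\rangle\big(\mathbb E[\tau_v\tau_{v'}]-\tfrac14(v,v')\big)\Big|\le Ct^{-7/2}e^X\,\frac{|k|e^n}\Lambda . \tag{25}$$

Note that $|\langle v,\phi\rangle|\le C|k|e^n/\Lambda$. Let $r$ be the distance between $\{x,y\}$ and $\{x',y'\}$.

We use two facts about a symmetric convex Gaussian event. Translating it cannot increase its probability (Anderson's inequality [16]). Translating it by a vector of Cameron–Martin norm $h$ retains at least the fraction $e^{-h^2/2}$ of its probability. The latter follows from the Cameron–Martin formula and Jensen's inequality.

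**Far dipoles, $r>10e^n$.** The paths defining $A_v$ and $A_{v'}$ are independent, and the shift by $v'/2$ does not affect the former. Therefore

$$\mathbb E[\tau_v\tau_{v'}]=e^{(v,v')/4}\,\Pi,$$

where $\Pi$ is the factor by which the shift $v/2$ changes the probability of $A_{v'}^\circ$.

This shift adds to the paths at $x'$ and $y'$ a drift that vanishes for $e^l\le r$ and is $O(e^{n-l})$ afterwards. Hence $1-C(e^n/r)^2\le\Pi\le1$. Moreover, $\Pi$ is the same for $v$ and $-v$.

The gradient bound $C/r$ for the lattice Green function gives $|(v,v')|\le Ce^n/r$. Combining the terms $v$ and $-v$ leaves

$$\big|\Pi\sinh\tfrac14(v,v')-\tfrac14(v,v')\big|\le C(e^n/r)^3.$$

The sum of these bounds with weights $e^{-4n}$ is at most $C$.

**Near dipoles, $r\le10e^n$.** The same gradient bound, summed along paths, gives

$$\sum_{\rm near}e^{-4n}|(v,v')|\le C(1+\mu e^{-2n})\le C.$$

It remains to bound $\mathbb E[\tau_v\tau_{v'}]$. Put

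$$a_l=\mathbb P(|\zeta_0(x)|\le X)\,\exp[-\mu_0/8\sigma-(s/8+\lambda)l].$$

Then $e^{2l}a_l$ grows at an exponential rate of at least $t^{3/2}$, and it exceeds 1 for $l\ge n_0$.

The number $\lambda$ is the lowest decay rate of our Brownian motion killed outside $[-X,X]$. Its survival probability up to time $l$ is at most $C\,\mathbb P(|\zeta_0(x)|\le X)e^{-\lambda l}$. For $l\ge X^2$, the eigenfunction expansion bounds its transition density below by

$$cX^{-1}e^{-\lambda l}\cos(\pi z/2X)\cos(\pi z'/2X).$$

The initial density is symmetric and unimodal, and $(v,v)=2(\mu_0/\sigma+sn)+O(1)$. It follows that

$$\mathbb E[e^{\mathcal L_v/2}1_{A_v}]\ge c\,a_n^2/X. \tag{26}$$

Undoing the shift of a single path costs a factor of at most $e^{X/2}$. So the constraint that $A_v$ imposes at $x$ up to time $l$ has probability at most $Ce^{X/2}a_l$.

Keep this constraint only up to $l(x)=\min\big(n,\ln\operatorname{dist}(x,\{x',y'\})\big)$, and drop it if $x\in\{x',y'\}$. Let $\pi_x$ be the probability of what is kept. Do the same at $y$. Summing over the sites within distance $13e^n$ of $\{x',y'\}$ gives

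$$\sum_x\pi_x\le2+Ce^{X/2}\sum_{l\le n}e^{2l}a_l\le Ct^{-3/2}e^{X/2}e^{2n}a_n, \tag{27}$$

and likewise for $y$.

On $A_v$ we have $\mathcal L_v\le1+\mathcal L_v^>$, where $\mathcal L_v^>$ is the part belonging to the kernel $u^>=U-\mu_0\mathrm{Id}-u_{[1,e^n]}$. The two retained constraints are independent of each other and of the pair $(\mathcal L_v^>,\tau_{v'})$.

By Eq. (6), the symbol of $u^>$ is at most $C+C|k|^{-2}(1+e^n|k|)^{-10}$. This gives $|\langle v,u^>v'\rangle|\le C$, and also the estimate $\langle v,u^>v\rangle\le C$ used in Eq. (26). A Gaussian shift and Anderson's inequality then yield $\mathbb E[e^{\mathcal L_v^>/2}\tau_{v'}]\le C$. Consequently

$$\mathbb E[\tau_v\tau_{v'}]\le CXa_n^{-2}\pi_x\pi_y .$$

By Eq. (27), the sum over near dipoles with weights $e^{-4n}$ is at most $CXt^{-3}e^X$. This proves Eq. (25).

**Conclusion.** There are at most $C\Lambda^2e^{2n'}$ dipoles in $\mathcal V_{n'}$, and the sum over $n\le n'$ is geometric. Hence

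$$\mathbb E\mathcal T^2\le\frac{\alpha^2U_k}{4\sigma}+C\,\mathcal N|k|^2t^{-7/2}e^X .$$

Insert this into Eq. (24) and use $U_k\ge c|k|^{-2}$. We obtain

$$1-\Delta(k)\le\frac{Ct^{-7/2}e^{\pi/\sqrt t}}{\ln(1/|k|)}\qquad\text{whenever}\qquad\ln(1/|k|)\ge C\mu t^{-3/2}. \tag{28}$$

## VI. RESULTS

### A. Screening length

Equations (4), (5), (23) and (28) prove our main result.

**Theorem.** *There are absolute constants $c,C,t_0>0$ with the following property. Let $\sigma=\frac\pi8(1+t)$ with $0<t\le t_0$, and let $\mu\ge C\ln(1/t)$. Statements (a) and (b) hold on every torus whose side is a power of two.*

*(a) On the Nishimori line, every mode with $\ln(1/|k|)\le t^Ce^{\pi/\sqrt t}$ satisfies*

$$K^{\rm scr}(k)\ge(1-t)K,\qquad\sigma^{\rm scr}(k)\le\frac\sigma{1-t}.$$

*(b) At every temperature $T\ge0$, every mode with $\ln(1/|k|)\ge C\mu t^{-3/2}$ satisfies*

$$\sigma^{\rm scr}(k)\ge c\,\sigma\,t^{7/2}e^{-\pi/\sqrt t}\ln(1/|k|).$$

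*(c) If also $\mu\le e^{\pi/\sqrt t}$, then on the Nishimori line*

$$t^Ce^{\pi/\sqrt t}\le\ln\xi\le t^{-C}e^{\pi/\sqrt t}.$$

*The upper bound in (c) holds at every temperature.*

Part (c) is Eq. (1). On the Nishimori line, part (b) and Eq. (5) also show that the screened stiffness tends to zero at long wavelengths.

### B. Universality

The constant $\pi$ in Eq. (1) does not depend on the core energy anywhere in the range $C\ln(1/t)\le\mu\le e^{\pi/\sqrt t}$. Conversely, at a fixed large $\mu$, the lower bound (a) applies down to $t=e^{-\mu/C}$.

This has a consequence at $\sigma=\pi/8$ itself. The error $e(k)$ is nondecreasing in $\sigma$, since an estimator may add independent noise and subtract it afterwards. Apply (a) with $t=e^{-\mu/C}$. At $\sigma=\pi/8$ on the Nishimori line, and for large $\mu$, it follows that

$$\xi\ge\exp\exp\exp(c\mu).$$

## VII. DISCUSSION AND CONCLUSIONS

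The point $\sigma=\pi/8$, $K=8/\pi$ lies inside the disorder-driven part of the phase boundary of Refs. [4–6], so their flows can be compared directly with the theorem.

In Scheidl's flow, the fugacity obeys $d\ln y^2/dl=4-\pi/2\sigma\ge4t/(1+t)$ and starts at $y=e^{-O(\mu)}$. This gives $\ln\xi=O(\mu/t)$. In the reduced flow of Carpentier and Le Doussal, the density of favourable sites grows at the rate $2t-3/(2l)$. This gives $\ln\xi=O\big((\mu+\ln\frac1t)/t\big)$. For $\mu=C\ln(1/t)$, both estimates are incompatible with part (a).

The following explanation of the discrepancy is heuristic and was not used above. The full fusion rule of Ref. [6] is

$$z_+=\frac{z_+'+z_+''}{1+z_+'z_-''+z_-'z_+''}.$$

Its denominator was dropped to obtain the travelling-wave equation. Suppose the typical value of $\ln z$ is $-X$. A vortex with $\ln z_+>X$ then binds a typical nearby antivortex, so the denominator cuts off the distribution at $+X$.

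A cutoff slows a travelling front by an amount of order $X^{-2}$ [14]. The front therefore stops at $X\simeq\pi/\sqrt t$ instead of reaching $X=0$. Polarizable pairs then appear with density about $e^{-X}$ per scale, and about $e^X$ scales are needed to change the stiffness. The interval $[-X,X]$ in Secs. IV and V is the rigorous counterpart of this cutoff.

Three limitations should be stated.

1. The lower bound is proved only on the Nishimori line. At other temperatures, including $T=0$, we have proved only the upper bound.
2. The core energy must grow logarithmically as $t\to0$. The limit $\sigma\downarrow\sigma_c(\mu)$ at fixed $\mu$, in particular at $\mu=0$, is not covered.
3. The length $\xi$ is defined through screening. We have not estimated the exponential decay rate of the spin correlation.

We conjecture that Eq. (1) holds along the entire frozen part of the phase boundary, with $t$ replaced by its renormalized value. A proof at fixed core energy would require exact control of the screening by small dipoles, which here only had to be bounded.

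## APPENDIX A: PAIRS OF ANCHORS

We prove Lemma 1. At stage 0 it follows from independence, with $G=\sum_{a\ne a'\in\mathcal W}g_0^2$.

Now consider stage $j+1$, so that $\mathcal W$ has side $5\ell_{j+2}$. Unindexed quantities refer to stage $j$. Let $\mathcal W^+$ be $\mathcal W$ enlarged by $100d$. Call two sites *far* if their distance exceeds $d/2$. Variables at far sites are independent, so

$$\mathbb E\sum_{a,a'\in\mathcal W^+\ \rm far}w(a)w(a')\lesssim\beta_j^2. \tag{A1}$$

**First bound.** Call $a\in\mathcal A_j$ *marked* if $2b^Mg(a)\ge1$. Only marked anchors receive a nonzero correction. Put

$$V(a)=Z(a)^\nu+2b^Mg(a)\,1_{\{a\text{ marked}\}}.$$

Call $a$ *active* if $V(a)>0$, in which case $V(a)\ge1$. Then

$$Z_{j+1}(\mathcal W)^\nu\lesssim\max_{\mathcal W^+}V,\qquad V^2/g\lesssim w .$$

We claim that if the active anchors in $\mathcal W^+$ form a set of diameter at most $d$, then at most one new anchor in $\mathcal W$ is occupied. We may assume that one is. The active set then lies within $29d$ of $\mathcal W$. Thinning sends all its occupied points to a single point, so they all have the same $c(a)$.

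If no anchor in $\mathcal W^+$ is marked, the claim follows. Otherwise the highest-ranked anchor $c_1$ in $\mathcal W^+$ is marked. It survives thinning and equals $c(a)$. All other marked anchors lie within distance $d$ of $c_1$ and do not survive. This proves the claim.

On $H_*$, the active set therefore has diameter greater than $d$. The anchor maximizing $V$ is then far from some other active anchor. Take $G=\sum_{\rm far}g(a)g(a')$, with the sum over $\mathcal W^+$ and the convention $0/0=0$. Then

$$G+Z_{j+1}(\mathcal W)^{2\nu}1_{H_*}/G\lesssim\sum_{\rm far}w(a)w(a'),$$

and Eq. (A1) applies.

**Second bound.** Let $c\ne c'$ be new anchors. They are more than $d$ apart. By construction,

$$Z_{j+1}(c)^{2\nu}\,\frac{g_{j+1}(c')}{g_{j+1}(c)}\lesssim g(c)g(c')+\sum_{c(a)=c}Z(a)^{2\nu}\,\frac{g(c')}{g(c)} .$$

The first term is at most $w(c)w(c')$. For a term of the sum there are two cases.

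- If $a$ is far from $c'$, then $g(c)\ge g(a)$ bounds the term by $w(a)w(c')$.
- If not, then $a$ is far from $c$. Also $c'$ lies within $20d$ of $r(a)$, so $g(c')\le g(c)$. The term is then at most $Z(a)^{2\nu}\le Z(a)^{2\nu}g(c)/g(a)\le w(a)w(c)$.

Each far pair occurs $\lesssim1$ times, and Eq. (A1) completes the proof.

## APPENDIX B: RELEASED DIPOLES

We prove Lemma 2.

**Releases are rare.** Consider the step from $i$ to $i+1$, where $i<j$, with squares $B'$ and $\mathcal W$ as in Sec. IV C. Let

$$\omega_i=\sup_B\mathbb E\sum_{a\in B}W_i(a)^3,$$

so that $\omega_0=0$.

By Lemma 1, $\mathbb E[Z(\mathcal W)^\nu;H_*]\lesssim\varphi_i^2$. If an occupied anchor $a$ moves to $c(a)\ne a$ in $B'$, then $g(c(a))\ge g(a)$. So the second bound of Lemma 1 shows that the sum of $Z(a)^{2\nu}$ over such anchors also has mean $\lesssim\varphi_i^2$.

On $H_a$ with $c(a)=a$, the release rule gives $W_{i+1}(a)\le2W_i(a)/b$. Hence

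$$\omega_{i+1}\le8b^{-1}\omega_i+b^C\varphi_i^2,$$

and therefore $\omega_i\lesssim\varphi_i^2$.

The release of a nonzero flow requires $H_*$, a move, or an existing pending flow. Thus the increment $\delta R=R_{i+1}-R_i$ is nonzero on a given square of side $\ell_{i+1}$ with probability at most $\varpi_i=b^C\varphi_i^2$. Releasing anchors are more than $\ell_{i+1}$ apart, so on such a square $B$ we always have

$$|\langle\delta R,h1_B\rangle|\le C\theta\|h1_B\|_{i+1}. \tag{B1}$$

By the definitions of $\varphi_i$ and $j_*$, we have $\varpi_i\ge e^{-X}$ and $\sum_{i<j_*}\varpi_i\le b^{-3}$.

**Moments.** Let $r=\lceil2X\rceil$. We show by induction, for all $h$, that

$$\mathbb E\langle R_i,h\rangle^2\le C\sum_{i'<i}\varpi_{i'}\,\|h\|_i^2,\qquad\|\langle R_i,h\rangle\|_{L^r}\le b^{-1/3}\|h\|_i . \tag{B2}$$

Both statements are trivial for $R_0=0$. Note that $\|h\|_i\le\|h\|_{i+1}$.

For a square $B$ of the $\ell_{i+1}$-grid, let $B^+$ be the union of the grid squares within distance $12\ell_{i+1}$ of it. By centring and independence, the variance increases by

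$$\sum_B\mathbb E\big[\langle\delta R,h1_B\rangle\,\langle2R_i+\delta R,h1_{B^+}\rangle\big].$$

Hölder's inequality, Eq. (B1) and the induction hypothesis bound this by $C\varpi_i^{1-1/r}\|h\|_{i+1}^2$. Since $\varpi_i^{-1/r}\le2$, the variance bound follows.

For the $L^r$ bound we use Rosenthal's inequality [17]. For independent centred variables $V_B$ and $r\ge2$, it states that

$$\Big\|\sum V_B\Big\|_{L^r}\le Cr\Big[\Big(\sum\mathbb EV_B^2\Big)^{1/2}+\Big(\sum\mathbb E|V_B|^r\Big)^{1/r}\Big].$$

It applies to our grid squares after they are divided into a bounded number of independent families.

Apply it to $R_i$ on the squares of side $\ell_i$, using Eq. (B2) on each square and

$$\Big(\sum_B\|h1_B\|_i^r\Big)^{1/r}\le b^{2/r-1}\|h\|_{i+1}.$$

Apply it to $\delta R$ on the squares of side $\ell_{i+1}$, using Eq. (B1). Together these give

$$\|\langle R_{i+1},h\rangle\|_{L^r}\le Cr(b^{-1}+\theta)\|h\|_{i+1}\le b^{-1/3}\|h\|_{i+1}.$$

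This proves Eq. (B2), and with it the first statement of Lemma 2.

**The maximum.** Put $\rho=u_{j+1}\operatorname{div}R_j/\sigma$ and $\ell=\ell_j$. Lattice derivatives of $u_{j+1}$ of order $m=1,2,3$ are bounded by $C(\ell+|x|)^{-m}$ and vanish beyond distance $b\ell+3$. Equation (B2) therefore bounds the $L^r$ norms of

$$\rho(x),\qquad\ell\nabla_1\rho(x),\qquad\ell\nabla_2\rho(x),\qquad\ell^2\nabla_1\nabla_2\rho(x)$$

by $Cb^{-1/3}\sqrt{\ln b}$.

The maximum of $|\rho|$ on a square of side $\ell$ is at most the average over that square of the sum of these four absolute values. The window $\mathcal W$ consists of $25b^2$ such squares, and $(25b^2)^{1/r}\le2$. Hence $\|\rho^*\|_{L^r}\le\eta/e$, and

$$\mathbb E[(1+\rho^*)^{2\nu};\rho^*>\eta]\le2^{2\nu}\,\mathbb E(\rho^*/\eta)^r\le Ce^{-2X}.$$
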